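\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\mb}{\overline m}
\newcommand{\Sh}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Hess}{Hess}

\title[Closed geodesics can concentrate on a null set]{Closed geodesics in a compact negatively curved manifold can concentrate on a null set}
\author{Claude}
\date{Autonomous unpublished manuscript}

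\begin{document}

\begin{abstract}
Let $M$ be a closed $n$-manifold with sectional curvature $-b^2\le K\le -1$.
Its closed geodesics equidistribute in $M$ with respect to the projection of the Bowen--Margulis measure.
We show that this projection can be singular with respect to volume for every $n\ge2$ and $b>2$.
In this range, the infimum of the Hausdorff dimension of the Bowen--Margulis measure is exactly $1+2(n-1)/b$.
If $b\le\frac{2n-2}{2n-3}$, the projection has a square-integrable density; thus for surfaces, quarter pinching is the exact threshold for absolute continuity.
We also prove the Katok--Knieper--Weiss conjecture on this projection for manifolds with a center of symmetry.
\end{abstract}

\maketitle

\section{Introduction}

The long closed geodesics of a closed, negatively curved manifold $M$ have a limiting distribution, and one may ask what it looks like on $M$.
In constant curvature it is the normalized volume.
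In variable curvature it still charges every open set, but this does not prevent it from living on a set of volume zero.

The starting point is the work of Margulis \cite{margulis} and Bowen \cite{bowen}.
Write $\mathcal P_T$ for the set of oriented primitive closed geodesics of length at most $T$, and $\lambda_w$ for the probability measure on the unit tangent bundle $SM$ given by arclength along $w\in\mathcal P_T$.
As $T\to\infty$,
\begin{equation}\label{margulis}
\#\mathcal P_T\sim\frac{e^{hT}}{hT}
\qquad\text{and}\qquad
\frac1{\#\mathcal P_T}\sum_{w\in\mathcal P_T}\lambda_w\to m\ \text{ weakly},
\end{equation}
where $h$ is the topological entropy of the geodesic flow and $m$ is the Bowen--Margulis measure.
The limiting distribution on $M$ is therefore $\mb=\pi_*m$, where $\pi\colon SM\to M$ is the footpoint projection.
Katok, Knieper, and Weiss \cite{kkw} met $\mb$ in computing the derivative of $h$ with respect to the metric.
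They conjectured that $\mb$ is the normalized volume only when $m$ is the Liouville measure; see also \cite{sutton,han}.

Projections of general invariant measures have been studied in some detail.
On a surface, Ledrappier and Lindenstrauss \cite{ll} proved that the projection preserves dimension up to $2$, and is absolutely continuous when the dimension exceeds $2$.
J\"arvenp\"a\"a, J\"arvenp\"a\"a, and Leikas \cite{jjl} showed that this does not extend to higher-dimensional manifolds.
Hovila, J\"arvenp\"a\"a, J\"arvenp\"a\"a, and Ledrappier \cite{hjjl} found, on every closed negatively curved surface, an ergodic measure whose projection is two-dimensional and singular.
In these examples one is free to choose the measure.
The measure $m$, by contrast, is dictated by the metric and has the largest possible entropy.
To our knowledge, it has not been known whether $\mb$ can be singular.

We show that it can, in every dimension, and we find the best dimension bound that curvature pinching allows.
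Here $\dim$ denotes the Hausdorff dimension of a measure.

\begin{maintheorem}\label{main}
Let $n\ge2$ and $b>2$.
\begin{enumerate}
\item Every closed $n$-manifold with $-b^2\le K\le-1$ has $\dim m>1+\frac{2(n-1)}{b}$.
\item For every $D>1+\frac{2(n-1)}b$, some closed $n$-manifold carries a nonempty $C^2$-open set of smooth metrics, all satisfying $-b^2<K<-1$ and
\[\dim\mb\le\dim m<D.\]
\end{enumerate}
In particular, $\mb$ can be singular with respect to volume.
\end{maintheorem}

The last assertion holds because $1+2(n-1)/b<n$.
Enclosing a null set of full $\mb$-measure in an open set and applying \eqref{margulis}, we can put it this way: there are open subsets of $M$ of arbitrarily small volume in which almost all long closed geodesics spend almost all of their time.
As $b\to\infty$, the dimension can be brought down toward $1$, that of a single curve.

Tighter pinching has the opposite effect.

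\begin{maintheorem}\label{main L2}
Let $M$ be a closed $n$-manifold with $-b^2\le K\le-1$.
If $b\le\frac{2n-2}{2n-3}$, then $\mb$ has a density in $L^2(M)$.
If $n\ge3$ and $b>\frac{4n-4}{4n-7}$, there are examples for which it does not.
\end{maintheorem}

For $n=2$ the constants in the two theorems meet.
So $\mb$ is absolutely continuous on every surface with $-4\le K\le-1$, and $4$ cannot be replaced by any larger number.
The absolute continuity in this case can also be deduced from \cite{ll} and Young's dimension formula \cite{young}.

The density cannot be expected to be bounded, however tight the pinching.
Call $x\in M$ a \emph{center of symmetry} if some isometry of $M$ fixes $x$ and has derivative $-\mathrm{Id}$ there.

\begin{maintheorem}\label{main symmetry}
Let $M$ be a closed, negatively curved $n$-manifold with a center of symmetry $x$.
Either $m$ is the Liouville measure, or $r^{-n}\,\mb(B(x,r))\to\infty$ as $r\to0$.
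In particular, the conjecture of Katok, Knieper, and Weiss holds for $M$.
\end{maintheorem}

On a surface, $m$ is the Liouville measure only in constant curvature \cite{katok}.
Thus in any metric of variable negative curvature invariant under a hyperelliptic involution, closed geodesics pile up at the fixed points.

The closest construction to ours that we know is that of Erchenko and Katok \cite{ek}, who raise the entropy of a surface by shrinking part of it.
Our task is different, since we must keep the curvature bounded and keep the entropy nearly as small as possible.
We shrink a large hyperbolic manifold by a factor of about $b$ near the convex core of a subgroup with critical exponent just above $(n-1)/b$.
The core then carries slightly more entropy than the rest of the manifold, which is enough to attract nearly all of $m$.
But geodesics near the core separate at rate about $b$, and this forces the dimension down.

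The paper is arranged as follows.
After recalling some standard facts, we estimate the measure of small balls in $SM$.
These estimates give the first half of Theorem~\ref{main L2}, and Theorem~\ref{main symmetry}.
We then produce subgroups of prescribed growth, shrink their convex cores, and bound the resulting entropy.
Counting and equidistribution of closed geodesics locate the measure $m$, proving Theorem~\ref{main}.
Last, we apply the same construction to a hypersurface and complete the proof of Theorem~\ref{main L2}.

\section{Preliminaries}\label{prelim}

STANDING HYPOTHESIS:
Through Section~\ref{symmetry section}, $M=\G\backslash X$ is a closed, connected, smooth Riemannian manifold of dimension $n\ge2$ with $-b^2\le K\le-1$, and $X$ is its universal cover.
The letter $C$ denotes a positive constant, which may depend on $M$ and may change from line to line.

Give $SM$ and $SX$ the Sasaki metric.
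For $v\in SX$, write $v(t)$ for the geodesic with initial velocity $v$, write $v_t$ for its velocity at time $t$, and write $v^\pm\in\partial X$ for its endpoints.
Let $V_\xi(x)$ be the unit vector at $x$ pointing to $\xi\in\partial X$.
For $v\in S_xX$ and $y\in X$, define the \emph{cone} and the \emph{shadow}
\begin{align*}
\Delta(v,r)&=\{\xi\in\partial X:\angle(v,V_\xi(x))\le r\},\\
\Sh(x,y,\rho)&=\{\xi\in\partial X:[x,\xi)\text{ meets }B(y,\rho)\}.
\end{align*}
If $\eta,\xi\in\partial X$ subtend an angle $\theta$ at $x$, then by comparison with $\mathbb H^2$ the distance $\rho$ from $x$ to the geodesic joining them satisfies
\begin{equation}\label{parallelism}
\cosh\rho\cdot\sin(\theta/2)\le1.
\end{equation}

Let $U(v)$ be the second fundamental form of the unstable horosphere of $v$.
We use the following standard facts (see \cite{hi}).
The operator $U(v)$ is continuous in $v$, satisfies $\mathrm{Id}\le U\le b\,\mathrm{Id}$, and solves the Riccati equation $U'+U^2+R(\cdot,v_t)v_t=0$ along geodesics.
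It is at most the second fundamental form of any sphere with outer normal $v$.
Also $\norm{\nabla V_\xi}\le b$, so the sections $V_\xi\colon X\to SX$ are uniformly Lipschitz.
By Pesin's formula, the entropy of the Liouville measure is the mean of $\operatorname{tr}U$.
Hence
\begin{equation}\label{h lower}
h>n-1\quad\text{unless }K\equiv-1.
\end{equation}

We use the Patterson--Sullivan description of $m$ (see \cite{kaimanovich,roblin}).
There is a $\G$-equivariant family $(\mu_x)_{x\in X}$ of finite measures of full support on $\partial X$, unique up to scale, with
\[\frac{d\mu_x}{d\mu_y}(\xi)=e^{-h\beta_\xi(x,y)},\qquad \beta_\xi(x,y)=\lim_{z\to\xi}\,[d(x,z)-d(y,z)].\]
For a suitable scale, the lift of $m$ to $SX$ is given in the coordinates $(\eta,\xi,t)$, where $\eta=v^-$ and $\xi=v^+$, by
\begin{equation}\label{hopf}
dm=e^{2h(\eta|\xi)_x}\,d\mu_x(\eta)\,d\mu_x(\xi)\,dt.
\end{equation}
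The Gromov product $(\eta|\xi)_x$ lies between $0$ and the distance from $x$ to the geodesic.
The measure $m$ is ergodic and invariant under $v\mapsto-v$.
We use the same symbols for $m$, $\mb$, and their lifts.

\begin{lemma}[Sullivan's shadow lemma]\label{shadow}
For every $\rho>0$ there is $C_\rho$ such that
\[C_\rho^{-1}e^{-hd(x,y)}\le\mu_x(\Sh(x,y,\rho))\le C_\rho e^{-hd(x,y)}\quad\text{for all }x,y\in X.\]
\end{lemma}

Small $\rho$ are allowed because the shadow contains a cone at $y$ of angle depending only on $\rho$.
By full support and cocompactness, such cones have $\mu_y$-measure bounded below.

The \emph{dimension} $\dim\nu$ of a probability measure is the least Hausdorff dimension of a Borel set of full measure.
Lipschitz maps do not increase it.
If $\nu(B(z,r))\le Cr^s$ for all $z$ and $r$, then $\dim\nu\ge s$.
If $\limsup_{r\to0}\log\nu(B(z,r))/\log r\le s$ for $\nu$-a.e.\ $z$, then $\dim\nu\le s$.

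Finally, for any continuous Riemannian metric $g$ on $M$, let $h(g)$ be the critical exponent of $\sum_{\g\in\G}e^{-sd_g(o,\g o)}$.
It does not depend on $o$.
Since $g\le\kappa^2g'$ implies $h(g')\le\kappa h(g)$, it is continuous in the $C^0$ topology.
For negatively curved $g$ it equals the topological entropy \cite{manning}.

\section{Measuring Small Balls}

\begin{lemma}\label{cones}
There is $C\ge1$ such that the following hold for all $v\in SX$ and $r\le1/C$.
\begin{enumerate}
\item If $d(v,w)\le r$, then $w^+\in\Delta(v,Cr)$ and $w^-\in\Delta(-v,Cr)$.
\item If $\xi\in\Delta(v,r)$ and $\eta\in\Delta(-v,r)$, then the geodesic from $\eta$ to $\xi$ has a tangent vector within $Cr$ of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=\pi v$.
In (1) we have $w=V_{w^+}(\pi w)$ and $d(x,\pi w)\le r$.
So $V_{w^+}(x)$ is within $Cr$ of $w$, hence of $v$.
On a fiber, angle and Sasaki distance are comparable at small scales, which gives $w^+\in\Delta(v,Cr)$.
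The same applies to $-v$ and $-w$.

In (2), the points $\eta$ and $\xi$ subtend an angle at least $\pi-2r$ at $x$.
By \eqref{parallelism}, the geodesic contains a point $p$ with $d(x,p)\le Cr$.
Its tangent vector there is $V_\xi(p)$, which is within $Cr$ of $V_\xi(x)$, hence of $v$.
\end{proof}

A geodesic spends time at most $2r$ in $B(v,r)$, and at least $r$ if it meets $B(v,r/2)$.
So Lemma~\ref{cones} and \eqref{hopf} yield the following.

\begin{corollary}\label{product}
For $v\in S_xX$ and all small $r$,
\[\tfrac rC\,\mu_x\big(\Delta(v,\tfrac rC)\big)\,\mu_x\big(\Delta(-v,\tfrac rC)\big)\le m(B(v,r))\le Cr\,\mu_x(\Delta(v,Cr))\,\mu_x(\Delta(-v,Cr)).\]
\end{corollary}

\begin{lemma}\label{frostman}
$m(B(v,r))\le Cr^{1+2h/b}$ for all $v\in SM$ and $r>0$.
In particular, $\dim m\ge1+2h/b$.
\end{lemma}

\begin{proof}
Let $r<1$ and $T=\frac1b\log\frac1r$.
Since $K\ge-b^2$, two rays from $x$ at angle at most $r$ are at distance at most $r\sinh(bT)/b<1$ at time $T$.
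Thus $\Delta(v,r)\subseteq\Sh(x,v(T),1)$, and $\mu_x(\Delta(v,r))\le Cr^{h/b}$ by Lemma~\ref{shadow}.
Apply Corollary~\ref{product}.
\end{proof}

We now bound the dimension from above.
Let $\lambda(v)$ be the smallest eigenvalue of $U(v)$, and put $\chi=\int\lambda\,dm\ge1$.
For $x\in M$, let $-k(x)^2$ be the largest sectional curvature at $x$.

\begin{lemma}\label{dimension chi}
$\dim m\le1+2h/\chi$.
\end{lemma}

\begin{proof}
Fix $\eps\in(0,\frac12)$.
By uniform continuity of $\lambda$, there is $\rho\in(0,1)$ with the following property: if $T\ge1$ and $d(v(t),w(t))\le2\rho$ on $[0,T]$, then $\lambda(w_t)\ge\lambda(v_t)-\eps$ on $[0,T]$.

Let $v\in S_xX$, $T\ge3$, and $\xi\in\Sh(x,v(T),\rho)$.
Join $v(T)$ to a point of $[x,\xi)\cap B(v(T),\rho)$ by a geodesic segment.
Write this segment as $s\mapsto w^s(t_s)$, $s\in[0,1]$, where $w^s\in S_xX$ and $\abs{t_s-T}\le\rho$.
Then $d(w^s(T),v(T))\le2\rho$, so by convexity $d(w^s(t),v(t))\le2\rho$ on $[0,T]$.

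Let $J$ be the Jacobi field along $w^s$ with $J(0)=0$ and $J'(0)=\partial_sw^s$.
Its norm is nondecreasing, $\abs{J(1)}\ge\abs{J'(0)}$, and $(\log\abs J)'\ge\lambda(w^s_t)$ when $J\ne0$.
Hence
\[\abs{J(t_s)}\ge\abs{J(T-1)}\ge\abs{\partial_sw^s}\exp\int_1^{T-1}(\lambda(v_t)-\eps)\,dt.\]
By the Gauss lemma, the speed of the segment is at least $\abs{J(t_s)}$.
Its length is at most $\rho<1$, so integrating in $s$ gives
\[\angle(v,V_\xi(x))\le\exp\Big(-\int_1^{T-1}(\lambda(v_t)-\eps)\,dt\Big).\]

By Birkhoff's theorem, for $m$-a.e.\ $v$ and all large $T$ we therefore have
\[\Sh(x,v(T),\rho)\subseteq\Delta\big(v,e^{-(\chi-2\eps)T}\big).\]
Lemma~\ref{shadow} gives $\mu_x(\Delta(v,r))\ge C_\rho^{-1}r^{h/(\chi-2\eps)}$ for all small $r$.
The same holds for $-v$, since $m$ is invariant under $v\mapsto-v$.
So $\dim m\le1+2h/(\chi-2\eps)$ by Corollary~\ref{product}.
Let $\eps\to0$.
\end{proof}

\begin{lemma}\label{riccati}
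$\chi\ge\frac1b\int k^2\,d\mb$.
\end{lemma}

\begin{proof}
The function $t\mapsto\lambda(v_t)$ is Lipschitz.
Let $t_0$ be a point of differentiability, and let $e$ be a parallel unit field which at $t_0$ is an eigenvector for $\lambda$.
Then $\lambda\le\langle Ue,e\rangle$, with equality at $t_0$.
So at $t_0$ the Riccati equation gives $\lambda'=\langle U'e,e\rangle\ge k^2-\lambda^2$.
Integrate over $t\in[0,1]$ and then against the invariant measure $m$.
We obtain $\int k^2\,d\mb\le\int\lambda^2\,dm\le b\chi$.
\end{proof}

\section{Square-Integrable Densities}

Let $B_1\subset B_2\subset B_3$ be concentric open balls in $X$ of radii $1,2,3$.
Let $\Sigma$ be the $(2n-2)$-manifold of unit vectors on $\partial B_3$ which point strictly inward.
For $f\in C_c^\infty(B_2)$, the X-ray transform $If(v)=\int f(v(t))\,dt$ is a smooth function on $\Sigma$, supported in a compact set $\Sigma_0$ independent of $f$.
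The next estimate is known (compare \cite{as}), and we recall how it is derived.

\begin{lemma}\label{xray}
$\norm{If}_{H^{1/2}}\le C\norm f_{L^2}$ for all $f\in C_c^\infty(B_1)$.
\end{lemma}

\begin{proof}
For a smooth weight $\omega$ on $SB_3$, let $I_\omega f(v)=\int\omega(v_t)f(v(t))\,dt$.
The ball $B_3$ is strictly convex and has no conjugate points, so $I_\omega^*I_\omega$ is a pseudodifferential operator of order $-1$ in its interior \cite{fsu}.
Hence $\norm{I_\omega f}_{L^2}\le C\norm f_{H^{-1/2}}$ for $f\in C_c^\infty(B_2)$.

The derivative of $If$ along a smooth vector field on $\Sigma$ is $\int df(J_v(t))\,dt$, where the Jacobi field $J_v$ depends smoothly on $v$.
In normal coordinates this has the form $\sum_jI_{\omega_j}(\partial_jf)$.
Therefore $\norm{If}_{H^1}\le C\norm f_{H^{1/2}}$.

Choose $\vartheta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$.
The map $f\mapsto I(\vartheta f)$ is bounded from $H^{-1/2}$ to $L^2$ and from $H^{1/2}$ to $H^1$.
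By interpolation it is bounded from $L^2$ to $H^{1/2}$.
\end{proof}

\begin{proposition}\label{L2}
If $b\le\frac{2n-2}{2n-3}$, then $\mb$ has a density in $L^2(M)$.
\end{proposition}

\begin{proof}
If $K\equiv-1$, then $\mb$ is the normalized volume.
Otherwise $2h/b>2n-3$ by \eqref{h lower}.

On the geodesics which cross $\Sigma$, write $m=\nu\times dt$ with $\nu$ a measure on $\Sigma$, and restrict $\nu$ to $\Sigma_0$.
Since $r\,\nu(B(v,r))\le m(B(v,Cr))$, Lemma~\ref{frostman} gives $\nu(B(v,r))\le Cr^{2h/b}$.
So $\nu$ has finite $(2n-3)$-energy.
In a chart of dimension $2n-2$, this energy is a constant multiple of $\int\abs{\hat\nu(\zeta)}^2\abs\zeta^{-1}d\zeta$ \cite[Chapter 12]{mattila}.
Thus $\nu\in H^{-1/2}$.
For $f\in C_c^\infty(B_1)$, Lemma~\ref{xray} now gives
\[\Big\lvert\int f\,d\mb\Big\rvert=\Big\lvert\int If\,d\nu\Big\rvert\le C\norm{If}_{H^{1/2}}\le C\norm f_{L^2}.\]
Hence $\mb$ has an $L^2$ density on $B_1$.
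Finitely many such balls project onto a cover of $M$.
\end{proof}

\section{Centers of Symmetry}\label{symmetry section}

In general $\mb(B(x,r))$ pairs the measure $\mu_x$ with its antipodal image.
At a center of symmetry the two coincide, and the pairing detects any failure of absolute continuity of $\mu_x$.

\begin{proof}[Proof of Theorem~\ref{main symmetry}]
Rescale so that the standing hypothesis holds.
Lift $x$ to $X$, and lift the symmetry to an isometry $\sigma$ fixing $x$.
Then $\sigma$ normalizes $\G$, so by uniqueness of the family $(\mu_y)$ we have $\sigma_*\mu_x=\mu_x$.
Also $V_{\sigma\eta}(x)=-V_\eta(x)$ for all $\eta\in\partial X$.

If $\xi\in\Delta(-V_\eta(x),r)$, then by Lemma~\ref{cones} the geodesic from $\eta$ to $\xi$ passes within $Cr$ of $x$.
It therefore spends time at least $r$ in $B(x,2Cr)$.
By \eqref{hopf},
\begin{align*}
\mb(B(x,2Cr))&\ge r\int\mu_x\big(\Delta(V_{\sigma\eta}(x),r)\big)\,d\mu_x(\eta)\\
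&=r\int\mu_x\big(\Delta(V_{\eta}(x),r)\big)\,d\mu_x(\eta).
\end{align*}

Suppose $r^{-n}\mb(B(x,r))$ does not tend to infinity.
By Fatou's lemma,
\[\liminf_{r\to0}r^{-(n-1)}\mu_x\big(\Delta(V_\eta(x),r)\big)<\infty\quad\text{for $\mu_x$-a.e.\ }\eta.\]
Identifying $\partial X$ with $S_xX$, we conclude that $\mu_x$ is absolutely continuous with respect to the spherical measure \cite[Theorem 2.12]{mattila}.
By absolute continuity of the stable and unstable foliations, the Liouville measure is equivalent, in the coordinates of \eqref{hopf}, to the product of two spherical measures and $dt$.
So $m$ is absolutely continuous with respect to the Liouville measure.
The latter is ergodic \cite{anosov}, and so the two are equal.
\end{proof}

\section{Subgroups of Prescribed Growth}

STANDING HYPOTHESIS:
For the rest of the paper, $g_0$ is the metric of curvature $-1$ on $\Hn$, and $d$ is its distance.
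The group $\G_0$ is a torsion-free cocompact lattice in which every convex cocompact subgroup is \emph{separable}, that is, an intersection of subgroups of finite index.

Such lattices exist for every $n$.
All surface groups have this property \cite{scott}, and so do the standard arithmetic lattices \cite{bhw}.
The latter also contain subgroups acting cocompactly on hyperplanes.

Fix $o\in\Hn$.
Write $\abs\g=d(o,\g o)$, and write $(\g|\g')$ for the Gromov product of $\g o$ and $\g'o$ at $o$.
Let $\delta_H$ be the critical exponent of a subgroup $H$.
Statements like the next one appear in \cite{lbowen,clwy}; the case we need has a short proof.

\begin{lemma}\label{schottky}
Let $0<\delta_1<\delta_2<\frac{n-1}2$.
Then $\G_0$ has a convex cocompact subgroup $H$ with $\delta_1<\delta_H<\delta_2$.
\end{lemma}

\begin{proof}
Put $q=n-1$, and choose $\theta$ and $\tau$ with $\delta_1<q\theta<\tau<\delta_2$.
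Note that $\theta<\frac12$ and $2\tau<q$.
Let $L$ be large; the constants below do not depend on $L$.
Any ball of radius $r$ contains at most $Ce^{qr}$ orbit points.
For a suitable fixed $W$, the set $A=\{\g\in\G_0:L-W\le\abs\g\le L\}$ has at least $C^{-1}e^{qL}$ elements.

Suppose $\g,s\in A$ and $(\g|s)>\theta L$.
Then $\g o$ is within $(1-\theta)L+C$ of the point of $[o,so]$ at distance $\theta L$ from $o$.
So for each $s$ there are at most $Ce^{q(1-\theta)L}$ such $\g$.
Suppose next that $\g\in A$ and $(\g|\g^{-1})>\theta L$.
Choose $\alpha\in\G_0$ with $\alpha o$ near the point of $[o,\g o]$ at distance $\theta L$ from $o$.
Then $\abs\alpha\le\theta L+C$ and $\abs{\alpha^{-1}\g\alpha}\le(1-2\theta)L+C$.
So there are at most $Ce^{q(1-\theta)L}$ such $\g$ as well.

Let $S=S^{-1}$ be a maximal symmetric subset of $A$ such that $(s|s')\le\theta L$ for all distinct $s,s'\in S$.
By maximality, every $\g\in A$ satisfies $(\g|\g^{-1})>\theta L$, or $(\g^{\pm1}|s)>\theta L$ for some sign and some $s\in S$.
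The two counts above give
\[\#S\ge C^{-1}e^{q\theta L}.\]
The points at distance $\theta L+1$ from $o$ on the segments $[o,s'o]$, $s'\in S$, are $2$-separated.
Those with $(s|s')\ge u$ lie in a ball of radius $\theta L-u+C$.
Hence
\begin{equation}\label{packing}
\#\{s'\in S:(s|s')\ge u\}\le Ce^{q(\theta L-u)}\qquad(s\in S,\ 0\le u\le\theta L).
\end{equation}

Let $s_1\cdots s_j$ be a reduced word in $S$.
Each product $(s_i^{-1}|s_{i+1})$ is at most $\theta L$, while $\abs{s_i}-2\theta L$ is large.
Induction on $i$, using the four-point inequality, gives $\big((s_1\cdots s_i)^{-1}\,\big|\,s_{i+1}\big)\le(s_i^{-1}|s_{i+1})+C$.
Therefore
\begin{equation}\label{reduced}
\abs{s_1\cdots s_j}\ge jL-2\sum_{i=1}^{j-1}(s_i^{-1}|s_{i+1})-Cj\ge j\big((1-2\theta)L-C\big).
\end{equation}
So $H=\langle S\rangle$ is free and its orbit map is a quasi-isometric embedding.
Thus $H$ is convex cocompact.

There are at least $(\#S-1)^j$ elements of $H$ with $\abs\g\le jL$.
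So $\delta_H\ge\frac1L\log(\#S-1)>\delta_1$ for large $L$.
On the other hand, \eqref{packing} and $2\tau<q$ give
\[\sum_{s'\in S\smallsetminus\{s^{-1}\}}e^{2\tau(s^{-1}|s')}\le C\sum_{u=0}^{\lfloor\theta L\rfloor}e^{2\tau u+q(\theta L-u)}\le Ce^{q\theta L}\]
for each $s\in S$.
By \eqref{reduced}, the series $\sum_{\g\in H}e^{-\tau\abs\g}$ is dominated by a geometric series with ratio $Ce^{(q\theta-\tau)L}$.
This ratio is less than $1$ for large $L$, so $\delta_H\le\tau<\delta_2$.
\end{proof}

\section{Shrinking a Convex Core}

For this section, fix a non-elementary convex cocompact subgroup $H<\G_0$.
Let $\delta=\delta_H$, and let $Y\subset\Hn$ be the convex hull of its limit set.
Move the basepoint so that $o\in Y$.
Write $N_R$ for the closed $R$-neighborhood of $Y$.

\begin{definition}
A subgroup $\G$ of finite index in $\G_0$ is \emph{$\ell$-separating} if $H\subseteq\G$ and $d(Y,\g Y)>\ell$ for all $\g\in\G\smallsetminus H$.
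\end{definition}

\begin{lemma}\label{separating}
There is an $\ell$-separating subgroup for every $\ell$.
\end{lemma}

\begin{proof}
Since $H$ acts cocompactly on $Y$, the elements $\g\in\G_0$ with $d(Y,\g Y)\le\ell$ fill finitely many double cosets $H\g H$.
By separability, some subgroup of finite index contains $H$ and omits a representative of each of these other than $H$ itself.
It then omits those double cosets entirely.
\end{proof}

A conformal factor which varies slowly enough affects the curvature almost as a constant would.

\begin{lemma}\label{factor}
Let $\eps>0$ and $b>e^{2\eps}$, and put $a=e^\eps/b$.
There is $R>3$ such that for every $\ell$-separating $\G$ with $\ell>2R+2$, some smooth $\G$-invariant function $\varphi\colon\Hn\to[a,e^{-\eps}]$ satisfies all the following.
\begin{enumerate}
\item $\varphi=a$ on $N_3$, and $\varphi=e^{-\eps}$ outside $\G N_R$.
\item The sectional curvatures of $\varphi^2g_0$ satisfy $e^{-\eps}\varphi^{-2}\le-K\le e^\eps\varphi^{-2}$.
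In particular, $-b^2<K<-1$.
\item $h(\varphi^2g_0)\ge\delta/a$ on $\G\backslash\Hn$.
\end{enumerate}
\end{lemma}

\begin{proof}
Convolve $d(\cdot,Y)$ with a smooth radial probability kernel supported in the unit ball.
The result $f$ is smooth and $H$-invariant, and $\abs{f-d(\cdot,Y)}\le1$.
Because $d(\cdot,Y)$ is $1$-Lipschitz, $\nabla f$ and $\Hess f$ are bounded by a constant depending only on $n$.

Given $\kappa\in(0,1)$, choose $R$ and a smooth $\omega\colon\R\to[\log a,-\eps]$ such that $\omega=\log a$ on $(-\infty,4]$, $\omega=-\eps$ on $[R-1,\infty)$, and $\abs{\omega'},\abs{\omega''}\le\kappa$.
Distinct $\G$-translates of $N_{R+1}$ are disjoint.
So we may put $\psi=\omega\circ f\circ\g^{-1}$ on $\g N_{R+1}$ for $\g\in\G$, and $\psi=-\eps$ elsewhere.
Then $\varphi=e^\psi$ is smooth and $\G$-invariant and satisfies (1).

For $g_0$-orthonormal vectors $e_1,e_2$, the curvature of $e^{2\psi}g_0$ in their plane is
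\[e^{-2\psi}\Big(-1-\abs{\nabla\psi}^2+\sum_{i=1,2}\big[(e_i\psi)^2-\Hess\psi(e_i,e_i)\big]\Big)=\varphi^{-2}(-1+O(\kappa)).\]
The implied constant depends only on $n$, so (2) holds for small $\kappa$.
Finally, for $\g\in H$ the segment $[o,\g o]$ lies in $Y$ and has length $a\abs\g$ in the new metric.
This gives (3).
\end{proof}

The next lemma says that when the copies of the core are far apart, moving between them creates almost no entropy.
The estimate is of the kind used for free products by Dal'Bo, Otal, and Peign\'e \cite{dop}.

\begin{lemma}\label{entropy}
Let $R>0$, $0<a\le a'\le1$, and $s>\max\{\delta/a,(n-1)/a'\}$.
The following holds for all sufficiently large $\ell$.
If $\G$ is $\ell$-separating, and $u$ is a continuous $\G$-invariant function with $u\ge a$ everywhere and $u=a'$ outside $\G N_R$, then $h(u^2g_0)\le s$ on $\G\backslash\Hn$.
\end{lemma}

\begin{proof}
Put $N=N_R$, and choose $\rho$ so that $N\subseteq H\cdot B(o,\rho)$.
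Assume $\ell>2R+1$.
Then distinct $\G$-translates of $N$ are at distance at least $1$, and the stabilizer of $N$ in $\G$ is $H$.
Write $d_u$ for the distance of $u^2g_0$.

Let $\g\in\G$, and choose a path from $o$ to $\g o$ whose length for $u^2g_0$ is at most $d_u(o,\g o)+1$.
Put $x_0=o$ and $N^0=N$.
Inductively, let $y_i$ be the last point of the path in $N^i$.
If the path does not end there, let $x_{i+1}$ be its next point in $\G N$, and let $N^{i+1}$ be the translate containing $x_{i+1}$.
The process stops with $y_j=\g o$ for some $j\ge0$.

Choose $\alpha_i,\alpha_i'\in\G$ carrying $N$ to $N^i$, with $d(\alpha_io,x_i)\le\rho$ and $d(\alpha_i'o,y_i)\le\rho$.
We may take $\alpha_0=1$ and $\alpha_j'=\g$.
Then $p_i=\alpha_i^{-1}\alpha_i'$ lies in $H$.
Also $r_i=(\alpha_{i-1}')^{-1}\alpha_i$ lies in $\G\smallsetminus H$, so $\abs{r_i}>\ell$.
Moreover
\[\g=p_0r_1p_1\cdots r_jp_j.\]
Between $y_{i-1}$ and $x_i$ we have $u=a'$, and elsewhere $u\ge a$.
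Therefore
\[d_u(o,\g o)+1\ge a\sum_{i=0}^j\abs{p_i}+a'\sum_{i=1}^j\abs{r_i}-2\rho(2j+1).\]

Let $P=\sum_{p\in H}e^{-sa\abs p}$, and let $Q_\ell$ be the sum of $e^{-sa'\abs r}$ over all $r\in\G_0$ with $\abs r>\ell$.
By the choice of $s$, we have $P<\infty$, and $Q_\ell\to0$ as $\ell\to\infty$.
Since the factors $p_i,r_i$ determine $\g$,
\[\sum_{\g\in\G}e^{-sd_u(o,\g o)}\le e^{s(1+2\rho)}P\sum_{j\ge0}\big(e^{4s\rho}PQ_\ell\big)^j.\]
None of $\rho,P,Q_\ell$ depends on $\G$ or $u$, and the right side is finite for large $\ell$.
\end{proof}

\section{Locating the Closed Geodesics}

If closed geodesics spend much time in some region, then shrinking that region must raise the entropy.
The precise statement is due to Katok \cite{katok}; here is a proof from \eqref{margulis}.

\begin{lemma}\label{katok}
Let $(M,g)$ be closed and negatively curved, and let $u$ be a positive continuous function on $M$.
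Then
\[h(u^2g)\int u\,d\mb\ge h(g),\]
where $\mb$ is the projected Bowen--Margulis measure of $g$.
\end{lemma}

\begin{proof}
Let $A>\int u\,d\mb$.
By equidistribution and Markov's inequality, for large $T$ a definite proportion of the $w\in\mathcal P_T$ satisfy $\int u\circ\pi\,d\lambda_w\le A$.
These curves have length at most $AT$ for $u^2g$, and they represent distinct conjugacy classes.
Each such class contains an element moving $o$ a distance at most $AT+C$ for $u^2g$.
By the count in \eqref{margulis}, at least $e^{h(g)T}/(CT)$ elements move $o$ by at most this distance.
Thus $A\,h(u^2g)\ge h(g)$.
\end{proof}

\begin{proposition}\label{construction}
Let $b>2$, and let $H<\G_0$ be convex cocompact with $\delta=\delta_H>(n-1)/b$.
For every $D>1+2\delta$, some finite cover of $\G_0\backslash\Hn$ carries a nonempty $C^2$-open set of smooth metrics with $-b^2<K<-1$ and $\dim m<D$.
\end{proposition}

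\begin{proof}
Choose $\eps\in(0,\frac16)$ so small that
\[b\delta>(n-1)e^{3\eps}\qquad\text{and}\qquad1+\frac{2\delta e^{6\eps}}{1-6\eps}<D.\]
Put $a=e^\eps/b$, $a'=e^{-2\eps}$, and $h_0=\delta/a$.
Then $a<a'$ and $h_0>(n-1)/a'$.
Take $R$ from Lemma~\ref{factor}.
Take $\ell>2R+2$ large enough for Lemma~\ref{entropy} with $s=h_0e^{\eps^2}$.
Let $\G$ be $\ell$-separating, let $M=\G\backslash\Hn$, and let $\varphi$ be given by Lemma~\ref{factor}.

We compare $g_1=\varphi^2g_0$ with a metric which is slightly smaller away from the core.
Put
\[\varphi'=\max\{e^{-\eps}\varphi,\,a\},\qquad u=\varphi'/\varphi,\qquad Z=\{x\in M:\varphi(x)>ae^\eps\}.\]
Then $u\le1$ everywhere, and $u=e^{-\eps}$ on $Z$.
Lemma~\ref{entropy} applies to $\varphi'$ and gives $h(u^2g_1)\le h_0e^{\eps^2}$.
By Lemma~\ref{factor}, $h(g_1)\ge h_0$, and on the compact set $M\smallsetminus Z$ the curvature of $g_1$ is at most $-b^2e^{-5\eps}$.
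So every smooth metric $g$ which is $C^2$-close to $g_1$ satisfies $-b^2<K<-1$, together with
\[h(g)>h_0e^{-\eps^2},\qquad h(u^2g)<h_0e^{2\eps^2},\qquad k^2>b^2e^{-6\eps}\text{ on }M\smallsetminus Z.\]

Fix such a $g$.
By Lemma~\ref{katok},
\[1-3\eps^2\le e^{-3\eps^2}\le\int u\,d\mb\le1-(1-e^{-\eps})\,\mb(Z)\le1-\frac\eps2\,\mb(Z).\]
Thus $\mb(Z)\le6\eps$.
Lemma~\ref{riccati} now gives $\chi\ge be^{-6\eps}(1-6\eps)$.
Since $u\le1$, we also have
\[h(g)\le h(u^2g)<b\delta e^{-\eps+2\eps^2}\le b\delta.\]
Therefore, by Lemma~\ref{dimension chi},
\[\dim m\le1+\frac{2h(g)}\chi\le1+\frac{2\delta e^{6\eps}}{1-6\eps}<D.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $K\equiv-1$ then $\dim m=2n-1$, and otherwise (1) follows from Lemma~\ref{frostman} and \eqref{h lower}.
For (2), we may assume $D<n$.
By Lemma~\ref{schottky}, there is a convex cocompact $H<\G_0$ with
\[\frac{n-1}b<\delta_H<\frac{D-1}2<\frac{n-1}2.\]
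Apply Proposition~\ref{construction}.
Finally, $\dim\mb\le\dim m$ because $\pi$ is Lipschitz, and a set of Hausdorff dimension less than $n$ has volume zero.
\end{proof}

\begin{remark}
The set of metrics is open, so it contains real analytic ones.
\end{remark}

\section{Concentration along a Hypersurface}

Together with Proposition~\ref{L2}, the following proves Theorem~\ref{main L2}.

\begin{proposition}
Let $n\ge3$ and $b>\frac{4n-4}{4n-7}$.
There is a closed $n$-manifold with $-b^2<K<-1$ for which $\mb$ does not have a density in $L^2$.
\end{proposition}

\begin{proof}
Decreasing $b$ if necessary, assume $b<\frac{n-1}{n-2}$.
Choose $\G_0$ and $H$ so that $H$ acts cocompactly on a hyperplane $Y$; then $\delta=n-2$.
Choose $\eps>0$ with $e^{2\eps}<b$ and $(n-1)e^{3\eps}<b(n-\frac74)$.
Let $a=e^\eps/b$ and $g=\varphi^2g_0$ be as in Lemma~\ref{factor}.
For large $\ell$, Lemma~\ref{entropy} with $a'=e^{-\eps}$ gives $h=h(g)\le(n-1)e^{2\eps}$.
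Hence
\begin{equation}\label{ha}
ha<n-\tfrac74.
\end{equation}
Since $g\ge a^2g_0$ with equality on $N_3$, the hyperplane $Y$ is convex for $g$, and $d_g=ad$ on $Y$.

Fix a unit vector $v$ tangent to $Y$ at $o$, and let $T$ be large.
Consider the points $y\in Y$ with $d(o,y)=T$ whose direction from $o$ is within $\pi/4$ of $\pm v$.
Among these choose a maximal set $Y^\pm$ which is $1$-separated for $d$.
Then $\#Y^\pm\ge C^{-1}e^{(n-2)T}$.
Put $\rho=a/5$, and let $E^\pm$ be the union of the $g$-shadows $\Sh(o,y,\rho)$ over $y\in Y^\pm$.
If two of these shadows met, their centers would be at $g$-distance at most $4\rho<a$; so they are disjoint.
By Lemma~\ref{shadow},
\[\mu_o(E^\pm)\ge C^{-1}e^{(n-2-ha)T}.\]

Let $w$ be a $g$-geodesic from a point of $E^-$ to a point of $E^+$, with $w(0)$ its closest point to $o$.
Its endpoints subtend an angle at least $\pi/3$ at $o$, so $d_g(o,w(0))\le C$ by \eqref{parallelism}.
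Asymptotic rays approach each other exponentially fast.
So for large $T$, the two halves of $w$ pass within $2\rho$ of points $y^-\in Y^-$ and $y^+\in Y^+$, respectively.

By convexity, the segment of $w$ between these two passages stays within $g$-distance $2\rho$ of $Y$.
It therefore lies in $N_3$ and is a $g_0$-geodesic segment.
Along it, the hyperbolic sine $F$ of the signed $d$-distance to $Y$ satisfies $F''=F$ in $g_0$-arclength, and $\abs F\le1$ at both ends.
Both ends are at $d$-distance at least $T-C$ from $w(0)$.
Hence $\abs F\le Ce^{-T}$ on $w([-1,1])$.

We have shown that $w([-1,1])$ lies in the set
\[W_T=\{x:d_g(o,x)\le C,\ d(x,Y)\le Ce^{-T}\},\]
which has volume at most $Ce^{-T}$.
By \eqref{hopf}, $\mb(W_T)\ge C^{-1}e^{2(n-2-ha)T}$.
If $\mb$ had an $L^2$ density, the Cauchy--Schwarz inequality would give $\mb(W_T)\le Ce^{-T/2}$.
Letting $T\to\infty$, we would find $ha\ge n-\frac74$, contrary to \eqref{ha}.
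\end{proof}

\section{What Remains}

Let $b_n$ be the supremum of those $b$ for which $-b^2\le K\le-1$ forces $\mb$ to be absolutely continuous in dimension $n$.
Theorems~\ref{main} and~\ref{main L2} give $\frac{2n-2}{2n-3}\le b_n\le2$, and so $b_2=2$.
We have not determined $b_n$ for $n\ge3$.
By Lemma~\ref{frostman}, every quarter-pinched $n$-manifold has $\dim m>n$, so an example showing $b_n<2$ cannot come from small dimension of $m$ alone.

\end{document}
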